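\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\IO}{I\underline{\Omega}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\coker}{coker}
\def\phi{\varphi}

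\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Higher test modules and the Hodge filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct higher test modules, a canonical filtration attached to any subvariety of a smooth variety in positive characteristic, whose lowest step is the parameter test module. We prove that, after reduction modulo a large prime, they recover Saito's Hodge filtration on the intersection complex of an arbitrary complex variety. In particular, we obtain intersection Du Bois complexes in positive characteristic without resolution of singularities.
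\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The dictionary between complex singularities and $F$-singularities has two layers. The first matches classes of singularities, such as rational and $F$-rational ones \cite{Smi97,Har98,MS97}. The second is finer and matches the sheaves which measure an arbitrary singularity. If $\pi\colon Y\to X$ is a resolution, then $\pi_*\omega_Y$ reduces modulo $p\gg0$ to the parameter test module $\tau(\omega_X)$, the smallest non-zero submodule of $\omega_X$ stable under the trace of Frobenius \cite{Smi00,Har01}.

The sheaf $\pi_*\omega_Y$ is only the lowest piece of Saito's Hodge filtration on the intersection complex $\IC_X$. The other pieces, and the intersection Du Bois complexes $\IO^i_X$ built from them, carry the Hodge theory of intersection cohomology and control higher rational singularities. Kawakami and Witaszek extended the first layer of the dictionary to higher Hodge degrees \cite{KW24,KW26}, and named Hodge modules in positive characteristic as a long-term aim. Here we extend the second layer, for all varieties and all Hodge degrees.

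\begin{definition}[see Definition \ref{def:tau}]\label{def:intro}
Let $P$ be a smooth affine variety over a perfect field $k$ of characteristic $p>0$, and let $X\subseteq P$ be reduced and closed of pure codimension $c$. Fix $m\geq0$. Choose a smooth lift $\Spec A$ of $P$ over $W_{m+1}(k)$ and a lift $\phi\colon A\to A$ of Frobenius, with trace $\psi$. Set
\[
\sH_m:=\bigoplus_\eta H^c_\eta(\omega_A),
\]
where $\eta$ runs over the generic points of $X$. Let $\sT_m\subseteq\sH_m$ be the smallest $A$-submodule such that
\begin{enumerate}
\item $\sT_m$ is preserved by $\psi$, and by $p^j\theta$ for every $j$ and every differential operator $\theta$ of order at most $j$, and
\item $\sT_m$ has non-zero image in $\sH_m/p\sH_m$ at every $\eta$.
\end{enumerate}
The \emph{$m$-th test module} of $X\subseteq P$ is
\[
\tau_m(X,P):=\{v\in\sH_0\mid p^mv\in\sT_m\}.
\]
\end{definition}
\noindent Only the smooth affine variety $P$ is lifted. No lift and no resolution of $X$ is involved.

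Our first theorem says that these modules behave like a Hodge filtration in every characteristic. We write $I$ for the ideal of $X$ and $\cD^{\leq j}_P$ for the differential operators of order at most $j$.

\begin{theoremA}[Section \ref{s:foundations}]\label{thm:A}
Let $X$ be a reduced closed subscheme, of pure dimension $d$ and codimension $c$, of a smooth variety $P$ over a perfect field of characteristic $p>0$. The modules of Definition \ref{def:intro} exist, do not depend on $A$ or $\phi$, and commute with \'etale base change. They glue to coherent subsheaves
\[
\tau_0\subseteq\tau_1\subseteq\tau_2\subseteq\cdots\subseteq\cH^c_X(\omega_P)
\]
with the following properties.
\begin{enumerate}
\item $\tau_0=\tau(\omega_X)$.
\item $\tau_m\cdot\cD_P^{\leq j}\subseteq\tau_{m+j}$ and $I\tau_m\subseteq\tau_{m-1}$, where $\tau_{-1}=0$.
\item On the smooth locus of $X$, the sheaf $\tau_m$ consists of all sections killed by $I^{m+1}$.
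\item If $0\leq i\leq d$ and $d-i<p$, then the graded de Rham complex
\[
\tau\Omega^i_X:=\gr^\tau_{d-i}\DR\big(\cH^c_X(\omega_P)\big)[i-d]\in D^b_{\rm coh}(X)
\]
is independent of $P$ up to isomorphism, and restricts to $\Omega^i$ on the smooth locus.
\end{enumerate}
\end{theoremA}

The main result of the paper identifies them with the Hodge filtration. We index the latter so that $F_0\IC_X=\pi_*\omega_Y$.

\begin{theoremA}[Theorem \ref{thm:main}]\label{thm:B}
Let $X$ be any closed subvariety of a smooth complex variety $P$, and fix $m\geq0$. Choose models of $X$, $P$ and $F_\bullet\IC_X$ over a finitely generated $\bZ$-subalgebra $S\subseteq\bC$. After enlarging $S$, for every closed point $s\in\Spec S$ we have
\[
(F_\ell\IC_X)_s=\tau_\ell(X_s,P_s)\quad\text{for all }\ell\leq m,
\qquad
(\IO^i_X)_s\cong\tau\Omega^i_{X_s}\quad\text{for all }0\leq i\leq\dim X.
\]
\end{theoremA}
\noindent The case $\ell=0$ is the theorem of Smith and Hara. There is no hypothesis on the singularities of $X$, and no ordinarity conjecture is needed. If $X$ is defined over $\bQ$, the conclusion holds for all but finitely many $p$.

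As a consequence, Frobenius sees higher rationality and the Hodge numbers of intersection cohomology.

\begin{corollaryA}\label{cor:C}
In the situation of Theorem \ref{thm:B}, after enlarging $S$, the following hold for every closed point $s$.
\begin{enumerate}
\item If $X$ is normal, then $X$ is pre-$m$-rational if and only if $\cH^{>0}(\tau\Omega^i_{X_s})=0$ for all $i\leq m$.
\item If $X$ is projective, then $\dim H^j(X_s,\tau\Omega^i_{X_s})=\dim\gr_F^iI\!H^{i+j}(X,\bC)$ for all $i,j$.
\end{enumerate}
\end{corollaryA}

For complete intersections we can say more. Call $\tau_m$ \emph{maximal} if it consists of all sections of $\cH^c_X(\omega_P)$ killed by $I^{m+1}$.

\begin{theoremA}[Subsection \ref{ss:lci}]\label{thm:D}
Let $X\subseteq P$ be as in Theorem \ref{thm:A}, and assume that $X$ is a local complete intersection.
\begin{enumerate}
\item If $\tau_m$ is maximal for a reduced Cartier divisor $Z\subseteq X$, then it is maximal for $X$ near $Z$.
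\item Suppose that $m<p$, that $P$ is affine, and that $x\in X$ is a closed point with $I\subseteq\fm_x^2$. Let $J\subseteq A$ be the preimage of $I$. Then $\tau_m$ is maximal at $x$ if and only if there is no non-zero $z\in H^d_x(A/J^{m+1})$ for which some $g\in A$, outside the minimal primes of $J$, satisfies $g\,\phi^e(z)=0$ for all $e\geq0$.
\end{enumerate}
Moreover, a complex local complete intersection variety is $m$-rational if and only if $\tau_m$ is maximal for its reductions modulo $p\gg0$.
\end{theoremA}
\noindent By \cite[Theorem C]{KW26}, for reductions of a normal local complete intersection, maximality of $\tau_m$ therefore agrees with $m$-$F$-rationality when $p\gg0$. We do not compare the two notions at a fixed small prime.

\subsection{Earlier work}
That Frobenius determines the Hodge filtration on crystalline cohomology is Mazur's theorem \cite{Maz73}. The closest work to ours is that of Dodd \cite{Dod22}, who extended Mazur's theorem to mixed Hodge modules of geometric origin. He starts from a Hodge module in characteristic zero and equips the $p$-adic completion of an integral model with a Frobenius structure. Proposition \ref{prop:divisibility} below is a truncated statement of this type, for which we give a direct proof. What is new here is an object which is defined for every embedded variety in characteristic $p$, by a minimality property, and the proof that the Hodge filtration has this property.

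In Hodge degree zero, Blickle \cite{Bli04} constructed an intersection homology $\cD$-module from $\tau(\omega_X)$; see \cite{DW26} for its relation to $F_0$. Intersection de Rham complexes along normal crossing divisors in characteristic $p$ are studied in \cite{SZ19}. Smallest stable submodules over truncated Witt rings appear as the quasi-test submodules of \cite{KTT24}. The trace of Frobenius modulo powers of $p$ on forms with higher order poles is central to the work of Beukers and Vlasenko \cite{BV23}, following Dwork. Finally, Proposition \ref{prop:DI} is a transposed form of the Deligne--Illusie decomposition \cite{DI87}, in the version using an embedding due to Fontaine--Messing and Kato \cite{FM87,Kat87}.

\section{Preliminaries}

\subsection{Notation and terminology}
\begin{itemize}
\item Varieties are integral. The field $k$ is perfect of characteristic $p>0$, and $\Lambda:=W_{m+1}(k)$. A bar denotes reduction modulo $p$.
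\item \emph{Coordinates} on a smooth scheme are functions $x_1,\dots,x_n$ defining an \'etale map to $\bA^n$.
\item $N[\fa]$ is the submodule of elements of $N$ killed by an ideal $\fa$.
\item $\cD$ is Grothendieck's ring of differential operators. In coordinates it has the basis $\partial^{[a]}=\partial^a/a!$. It acts on the right on $\omega$ by $(b\,dx)\partial^{[a]}=(-1)^{|a|}\partial^{[a]}(b)\,dx$, and hence on the local cohomology of $\omega$. All $\cD$-modules are right modules.
\item Let $M$ be a $\cD$-module and $\Theta$ a locally free sheaf of vector fields closed under brackets. The Spencer complex $M\otimes\bigwedge^{-\bullet}\Theta$ lives in degrees $\leq0$. For a commuting basis $\xi_j$ of $\Theta$, its differential is $u\otimes\xi_\alpha\mapsto\sum_{j\in\alpha}\pm u\xi_j\otimes\xi_{\alpha\smallsetminus j}$, where $\xi_\alpha=\bigwedge_{j\in\alpha}\xi_j$. A filtration $F$ of $M$ induces the filtration whose $\ell$-th piece in degree $-i$ is $F_{\ell-i}M\otimes\bigwedge^i\Theta$. When $\Theta$ is the tangent sheaf, we denote this complex by $\DR(M)$.
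\end{itemize}

\subsection{Traces of Frobenius lifts}\label{ss:traces}
Let $A$ be a smooth $\Lambda$-algebra. A \emph{Frobenius lift} is a ring endomorphism $\phi$ of $A$ which lifts the $p$-th power map and extends the Frobenius of $\Lambda$. It exists by smoothness, and it is finite and flat. A \emph{trace} of $\phi$ is an additive map $\psi\colon\omega_A\to\omega_A$ which satisfies $\psi(u\,\phi(b))=\psi(u)b$ and reduces to the Cartier operator $C$ modulo $p$. The Grothendieck trace is one.

The formation of $\Hom_A(\phi_*\omega_A,\omega_A)$ commutes with reduction modulo $p$, and the reduction is generated by $C$ over $F_*\bar A$. Hence any two traces of $\phi$ differ by premultiplication by a unit. A trace extends to \'etale $A$-algebras and acts on local cohomology.

Coordinates determine a \emph{standard} pair $(\phi,\psi)$, given by $\phi(x_i)=x_i^p$ and
\[
\psi\Big(\sum_{0\leq a_i<p}\phi(b_a)x^a\,dx\Big)=b_{(p-1,\dots,p-1)}\,dx.
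\]
From $\partial_i(\phi(b))=px_i^{p-1}\phi(\partial_ib)$ we get
\begin{equation}\label{eq:commute}
\psi(u\,\partial_i)=\psi(u\,x_i^{p-1})\,p\partial_i,\qquad
\psi(u\,x_i\partial_i)=\psi(u)\,p\,x_i\partial_i.
\end{equation}

Consider the subring
\[
\cE:=\sum_{j\geq0}p^j\cD^{\leq j}\subseteq\cD.
\]
For an $A$-submodule $N$ of a local cohomology module of $\omega_A$, or of a localisation of one, set
\[
\cC(N):=\psi(N)\cdot\cE.
\]

\begin{lemma}\label{lem:C}
The following statements hold.
\begin{enumerate}
\item $\cC(N)$ is independent of $(\phi,\psi)$ and commutes with \'etale base change.
\item If $\fa$ is a power of an ideal containing $p$, then $\phi(\fa)\subseteq\fa$, $\cE\fa=\fa\cE$, and $\cC(N)\fa=\cC(N\phi(\fa))$.
\item Suppose that $A$ has coordinates, and let $\cD^{(0)}$ be the ring generated by $A$ and the $\partial_i$. Then $\cC(N\cD^{(0)})=\cC(N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
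(1) If $A\to A'$ is \'etale, then $A'=A\cdot\phi(A')$. Thus $\psi(NA')=\psi(N)A'$, which gives the compatibility with base change. We may therefore assume that $A$ has coordinates.

Let $(\phi',\psi')$ be another pair, and write $\phi'(x_i)=\phi(x_i)+ph_i$. Taylor's formula reads $\phi'(b)=\sum_a(ph)^a\phi(\partial^{[a]}b)$. Define
\[
\psi''(u):=\sum_a\psi(uh^a)\,p^{|a|}\partial^{[a]}.
\]
The Leibniz rule $\partial^{[a]}b=\sum_{a'+a''=a}\partial^{[a']}(b)\partial^{[a'']}$ gives $\psi''(u)b=\psi''(u\phi'(b))$. So $\psi''$ is a trace of $\phi'$, and $\psi'(N)=\psi''(N)\subseteq\psi(N)\cE$. We conclude by symmetry.

(2) We have $\phi(b)\equiv b^p$ modulo $p$, and $[\theta,b]\in p\cE$ for $\theta\in\cE$ and $b\in A$. This gives the first two claims for ideals containing $p$, and hence for their powers. Then $\psi(N)\cE\fa=\psi(N)\fa\cE=\psi(N\phi(\fa))\cE$.

(3) The group $N':=N+\sum_iN\partial_i$ is an $A$-module, and $\cC(N')\subseteq\cC(N)$ by \eqref{eq:commute}. Now iterate.
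\end{proof}

\subsection{Residues}
Suppose that $A$ has coordinates $x_i$. Let $X\subseteq\Spec A$ be closed of pure codimension $c\geq0$, and set $H:=H^c_X(\omega_A)$. Let $A':=A[w_1,\dots,w_r]$, choose $f_1,\dots,f_r\in A$, and put $t_j:=w_j-f_j$. If $X'\subseteq\Spec A'$ is the graph of $f|_X$, then
\[
H':=H^{c+r}_{X'}(\omega_{A'})=\bigoplus_{a\geq0}H\,t^{-a}\frac{dw}{t_1\cdots t_r}.
\]
The \emph{residue} $\Res\colon H'\to H$ is the coefficient of the term $a=0$. It is defined over any base ring and commutes with base change. It is a special case of Grothendieck's residue \cite[III.9]{Har66}, which exists for every smooth morphism and is independent of the coordinates.

\begin{lemma}\label{lem:res}
With respect to the coordinates $(x,w)$, we have $\Res(u\,\partial_{w_j})=0$ and $\Res(u\,\partial_{x_i})=\Res(u)\partial_{x_i}$. Over $\Lambda$, the residue commutes with the standard traces.
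\end{lemma}
\begin{proof}
By induction we may take $r=1$, so that $H'=H[w][1/t]\,dw\big/H[w]\,dw$. Expand in powers of $w^{-1}$, that is, map $H[w][1/t]$ to $H((w^{-1}))$. The residue becomes the coefficient of $dw/w$, and derivations act termwise. This proves the first two formulas. The operator
\[
\sum u_jw^j\frac{dw}{w}\longmapsto\sum\psi(u_{pj})w^j\frac{dw}{w}
\]
has the semilinearity of a trace and agrees with the standard trace on $H[w]\,dw$. It therefore agrees with it on the localisation, and we compare the coefficients of $dw/w$.
\end{proof}

\subsection{Hodge modules}\label{ss:hodge}
Let $X$ be a closed subvariety, of dimension $d$ and codimension $c$, of a smooth complex variety $P$. We regard $\IC_X$ as the unique simple $\cD$-submodule of $\cH^c_X(\omega_P)$ \cite{BK81}. Its Hodge filtration is indexed so that $F_\ell\IC_X=\cH^c_X(\omega_P)[I^{\ell+1}]$ on the smooth locus. By definition,
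\[
\IO^i_X=\gr^F_{d-i}\DR(\IC_X)[i-d].
\]
We use the following results of Saito.
\begin{enumerate}
\item[(S1)] Morphisms of mixed Hodge modules are strict for $F$. The filtered direct image of a mixed Hodge module under a projective morphism is strict, and its cohomology sheaves underlie the cohomology of the Hodge-theoretic direct image \cite[Theorem 2.14]{Sai90}.
\item[(S2)] Let $Y$ be smooth of dimension $d$, and let $j\colon U\to Y$ be the complement of a simple normal crossing divisor $E$. The filtered $\cD$-module of $j_!\bQ^H_U[d]$ is resolved by $L_Y\otimes\cD_Y$, where
\[
L_Y:=\omega_Y\otimes\textstyle\bigwedge^{-\bullet}T_Y(-\log E)\cong\Omega^\bullet_Y(\log E)(-E)[d]
\]
and $F_\ell L_Y$ is the part in degrees $\geq-\ell$. See \cite[3.11]{Sai90}; this is dual to \cite[Proposition 3.1]{MP19}.
\end{enumerate}

\section{Definition and foundational properties of higher test modules}\label{s:foundations}

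Let $X\subseteq P$ be as in Theorem \ref{thm:A}. Until Subsection \ref{ss:complexes} we assume that $P$ is affine. Fix a smooth lift $\Spec A$ over $\Lambda$, and let $J\subseteq A$ be the preimage of $I$. For $j\leq m$, the module $\sH_j$ is formed using the lift $A/p^{j+1}$.

Since $A$ is Gorenstein, $H^j_\eta(\omega_A)=0$ for $j\neq c$, and $H^c_X(\omega_A)\subseteq\sH_m$ is the kernel of the differential in the Cousin complex. We obtain identifications
\begin{equation}\label{eq:levels}
\sH_m/p^{m+1-j}\sH_m=\sH_{m-j}\xrightarrow[\cong]{\ p^j\ }p^j\sH_m=\sH_m[p^{m+1-j}].
\end{equation}
For $v\in\sH_0$, we have $p^mv\in H^c_X(\omega_A)$ if and only if $v\in H^c_X(\omega_P)$.

An $A$-submodule $N\subseteq\sH_m$ is \emph{stable} if $N\cE\subseteq N$ and $\cC(N)\subseteq N$. It is \emph{full} if $N_\eta\not\subseteq p(\sH_m)_\eta$ for every generic point $\eta$ of $X$. By Lemma \ref{lem:C}, stability is independent of $(\phi,\psi)$ and is preserved by localisation. By the same lemma, the finitely generated module
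\[
\sO_m:=H^c_X(\omega_A)[J^{m+1}]=\Ext^c_A(A/J^{m+1},\omega_A)
\]
is stable.

\subsection{Existence}

\begin{lemma}\label{lem:smooth}
If $X$ is smooth, then $\sO_m$ is full, $\cC(\sO_m)=\sO_m$, $\sO_mJ\subseteq p\sO_m$, and every full stable submodule contains $\sO_m$.
\end{lemma}
\begin{proof}
The claims are local. We may assume that $X$ is irreducible and that there are coordinates $(x_1,\dots,x_d,t_1,\dots,t_c)$ with $J=(p,t)$. We use the standard trace. Put $R:=A/(t)$ and $\delta:=dx\,dt/(t_1\cdots t_c)$. The coordinates identify the $t$-adic completion of $A$ with $R[[t]]$, and so
\begin{equation}\label{eq:smoothO}
H^c_X(\omega_A)=\bigoplus_{a\geq0}R\,t^{-a}\delta,\qquad
\sO_m=\bigoplus_{a\geq0}p^{|a|}R\,t^{-a}\delta.
\end{equation}
For $b\in R$ we have $(b\delta)\partial_t^{[a]}=bt^{-a}\delta$, and hence $\sO_m=(R\delta)\cE$. The trace maps $R\delta$ onto itself. It maps $Rt^{-a}\delta$ into $Rt^{-a/p}\delta$ if $p\mid a$, and to zero otherwise. The first three claims follow.

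Let $N$ be full and stable. After multiplying an element of $N$ by suitable functions, we find $u\in N\cap H^c_X(\omega_A)$ whose reduction is $b\delta$ with $0\neq b\in\bar R$. For $e\gg0$ the module $\psi^e(uA)$ lies in $R\delta$. Its reduction is $C^e(b\,\omega_X)$, which equals $\omega_X$ for $e\gg0$ because $X$ is smooth. By Nakayama's lemma $R\delta\subseteq N$, and thus $\sO_m\subseteq N$.
\end{proof}

\begin{theorem}\label{thm:exist}
There is a smallest full stable submodule $\sT_m\subseteq\sH_m$. If $g\in A$ is such that $X_g$ is smooth and dense in $X$, and $\fa:=(p,g)$, then
\begin{equation}\label{eq:formula}
\sT_m=\sum_{e\geq0}\cC^e(\sO_m\fa^r)\qquad\text{for all }r\gg0.
\end{equation}
In particular, $\sT_m\subseteq\sO_m$, equality holds on the smooth locus of $X$, and $\sT_m$ commutes with \'etale base change.
\end{theorem}
\begin{proof}
Write $\sO=\sO_m$. By Lemma \ref{lem:smooth}, $\cC(\sO)_g=\sO_g$. Hence $\sO\fa^b\subseteq\cC(\sO)$ for some $b$.

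Let $N$ be full and stable. By Lemma \ref{lem:smooth} again, $\sO\fa^r\subseteq N$ for some $r$, which we take to be minimal. Put $j:=\lceil r/p\rceil+m$. Since $p^{m+1}=0$, we have $\phi(\fa^j)\subseteq(p,g^p)^j\subseteq\fa^r$. Lemma \ref{lem:C}(2) now gives
\[
N\supseteq\cC(\sO\fa^r)\supseteq\cC(\sO)\fa^j\supseteq\sO\fa^{j+b}.
\]
Thus $r\leq j+b$, and so $r\leq2(m+b+1)$. This bound does not depend on $N$.

For $r\geq2(m+b+1)$, the right hand side of \eqref{eq:formula} is therefore contained in every full stable submodule. It is itself full and stable. The last assertions follow from \eqref{eq:formula} and Lemmas \ref{lem:C}(1) and \ref{lem:smooth}.
\end{proof}

\begin{definition}\label{def:tau}
The \emph{$m$-th test module} is $\tau_m=\tau_m(X,P):=\{v\in\sH_0\mid p^mv\in\sT_m\}$.
\end{definition}

\begin{lemma}\label{lem:levels}
For $j\leq m$, the reduction map sends $\sT_m$ onto $\sT_{m-j}$. Moreover, $\sT_mJ\subseteq p\sT_m$.
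\end{lemma}
\begin{proof}
The image of $\sT_m$ in $\sH_{m-j}$ and the preimage of $\sT_{m-j}$ in $\sH_m$ are both full and stable. This proves the first claim.

For the second, let $N:=\{u\in\sT_m\mid uJ\subseteq p\sT_m\}$. It is full by Lemma \ref{lem:smooth}. It is preserved by $\cE$ because $\cE J=J\cE$. It is preserved by $\psi$ because $\psi(u)J=\psi(u\phi(J))\subseteq\psi(uJ)$. Hence $N=\sT_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}, except for {\rm(4)}]
Two smooth lifts of $P$ are related by an isomorphism which is the identity modulo $p$. It preserves fullness and stability, so it matches the two modules $\sT_m$. It also commutes with the two maps $p^m\colon\sH_0\to\sH_m$. Thus $\tau_m$ does not depend on $A$.

By Theorem \ref{thm:exist}, $\tau_m$ is a finitely generated submodule of $H^c_X(\omega_P)[I^{m+1}]$ which commutes with \'etale base change. So these modules glue. Statement (3) follows from \eqref{eq:smoothO}. For $m=0$ we have $\cE=A$, $\sO_0=\omega_X$ and $\psi=C$, which gives (1).

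Let $v\in\tau_{m-j}$ and $\theta\in\cD^{\leq j}$. By Lemma \ref{lem:levels}, some $u\in\sT_m$ reduces to $p^{m-j}v$ in $\sH_{m-j}$. Then $p^m(v\theta)=u\cdot p^j\theta\in\sT_m$, so $v\theta\in\tau_m$.

Finally, let $v\in\tau_m$ and $b\in J$. Then $p^mvb\in p\sT_m$ by Lemma \ref{lem:levels}. By \eqref{eq:levels} this means that $p^{m-1}vb\in\sT_{m-1}$ if $m>0$, and that $vb=0$ if $m=0$. This proves (2).
\end{proof}

\subsection{Independence of the embedding}\label{ss:complexes}

\begin{lemma}\label{lem:product}
Let $t$ be the coordinate on $\bA^1$. Then
\[
\tau_m(X\times0,P\times\bA^1)=\bigoplus_{j=0}^m\tau_{m-j}(X,P)\,t^{-j}\frac{dt}{t}.
\]
\end{lemma}
\begin{proof}
We may assume that $P$ is affine. We mark the objects attached to $X\times0$ with a prime and take $\phi(t)=t^p$. Then
\[
\sH'_m=\bigoplus_{j\geq0}\sH_m\,t^{-j}\frac{dt}t,\qquad
\psi'\Big(ut^{-j}\frac{dt}t\Big)=\psi(u)\,t^{-j/p}\frac{dt}t,
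\]
where the last expression is zero unless $p\mid j$. The submodule $\bigoplus_jp^j\sT_m\,t^{-j}dt/t$ is full and stable, so it contains $\sT'_m$.

Conversely, $\{u\in\sH_m\mid u\,dt/t\in\sT'_m\}$ is stable, and it is full by \eqref{eq:smoothO}. So it contains $\sT_m$. Applying $p^j\partial_t^{[j]}$ shows that $\sT'_m=\bigoplus_jp^j\sT_m\,t^{-j}dt/t$. We conclude by taking $p$-torsion, using $p^j\sT_m\cong\sT_{m-j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}{\rm(4)}]
By (2), $\gr^\tau_\ell\DR$ is a complex of coherent $\cO_X$-modules. We can compare two embeddings through their product. So it suffices to consider embeddings $X\subseteq P'$ and $X\subseteq P$ which are compatible with a smooth morphism $q\colon P'\to P$, say of relative dimension $r$. The residue along $q$ and the map $T_{P'}\to q^*T_P$ define a map
\[
\DR\big(\cH^{c+r}_X(\omega_{P'})\big)\longrightarrow\DR\big(\cH^c_X(\omega_P)\big).
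\]
We claim that it is a filtered map of complexes, and a quasi-isomorphism on $\gr^\tau_\ell$ for $\ell<p$.

This is local. Choose relative coordinates for $q$, and subtract functions on $P$ so that they vanish on $X$. We get an \'etale map $P'\to P\times\bA^r$ taking $X$ isomorphically to $X\times0$. By \'etale base change and induction, we may assume that $P'=P\times\bA^1$. The claim then follows from Lemma \ref{lem:product}, because $(t^{1-j}dt/t)\partial_t=j\,t^{-j}dt/t$ and $j$ is invertible for $0<j<p$.

When $X$ is smooth we may take $P=X$, and we obtain $\tau\Omega^i_X=\omega_X\otimes\bigwedge^{d-i}T_X=\Omega^i_X$.
\end{proof}

\section{Higher test modules and the Hodge filtration}\label{s:main}

In this section we prove Theorem \ref{thm:B}. Its first assertion is local on $P$, so we assume that $P$ is a smooth affine complex variety with coordinates $x_1,\dots,x_n$. Increasing $m$, we also assume that $m\geq d=\dim X$.

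We will show that $\sT_m=\sum_\ell p^\ell F_\ell\IC_X$ after reduction. A resolution of $X$ need not admit a Frobenius lift, so we first embed it in a variety which does.

\subsection{Embedding a resolution}\label{ss:toric}
Choose $g\in\cO(P)$ such that $U:=X_g$ is smooth and non-empty. Let $\pi\colon Y\to X$ be a projective resolution which is an isomorphism over $U$, and such that $E=\sum E_i:=Y\smallsetminus U$ is a simple normal crossing divisor.

Write each $\cO_Y(E_i)$ as a quotient of two line bundles which are very ample over $P$. These line bundles define a morphism from $Y$ to a product $V_0$ of projective spaces, and $\cO_Y(E_i)$ is the pullback of a line bundle $\mathcal L_i$ on $V_0$. Let $V$ be the total space of $\bigoplus_i\mathcal L_i$. The canonical sections of the $\cO_Y(E_i)$ give a closed embedding
\[
Y\hookrightarrow Q:=V\times P,
\]
say of codimension $c'$. (If $E$ is empty, then $Y=X$ and $V$ is a point.)

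The variety $V$ is smooth and toric, and its toric charts are affine spaces. Let $G_i\subseteq Q$ be the divisor where the $i$-th fibre coordinate vanishes, and let $G:=\sum G_i$. In every chart $G_i$ is a coordinate hyperplane, and $G_i|_Y=E_i$.

Let $\Theta:=T_Q(-\log G)=\Theta'\oplus T_P$, where $\Theta'$ is the part tangent to $V$. Define
\[
B:=\cH^{c'}_Y(\omega_Q),\qquad F_\ell B:=B[I_Y^{\ell+1}],
\]
and consider the filtered Spencer complexes
\[
K:=B\otimes\textstyle\bigwedge^{-\bullet}\Theta'\ \subseteq\ L:=B\otimes\bigwedge^{-\bullet}\Theta.
\]
Then $K$ is a complex of $\cD_P$-modules, and $L$ is the total complex of $\DR_P(K)$. Each $F_\ell K$ is a complex of coherent sheaves with proper support over $P$ and with $\cO_P$-linear differentials.

Since $F_0B=\omega_Y$, the complex $L_Y$ of (S2) is a filtered subcomplex of $L$. We have
\begin{equation}\label{eq:koszul}
\gr_\ell L_Y\to\gr_\ell L\ \text{ is a quasi-isomorphism whenever $\ell!$ is invertible.}
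\end{equation}
Indeed, in degrees at most $\ell$ we have $\gr B=\omega_Y\otimes\mathrm{Sym}\,N_{Y/Q}$. So $\gr_\ell L$ is, up to a twist by $\omega_Y$, a Koszul complex of the map $\Theta|_Y\to N_{Y/Q}$. As $Y$ is transversal to $G$, this map is surjective with kernel $T_Y(-\log E)$. The same argument applies over any base over which $(Y,E)$ has relative simple normal crossings.

Choose a multiple $h$ of $g$ such that $X_h$ is non-empty and maps to a single toric chart of $V$. Over $P_h$, the variety $Y$ is the graph of a map from $X_h$ to this chart. Restricting to $P_h$ and applying Lemma \ref{lem:res}, we get a non-zero $\cD_P$-linear map
\[
\rho\colon H^0(Q,K)\longrightarrow H^c_{X_h}(\omega_{P_h}).
\]
Here and below, $H^j(Q,-)$ denotes hypercohomology.

\begin{proposition}\label{prop:char0}
For every $\ell$, we have $H^j(Q,F_\ell K)=0$ for $j\neq0$, and $\rho$ maps $H^0(Q,F_\ell K)$ onto $F_\ell\IC_X$.
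\end{proposition}
\begin{proof}
By \eqref{eq:koszul}, the map $L_Y\otimes_{\cO_P}\cD_P\to L\otimes_{\cO_P}\cD_P$ is a filtered quasi-isomorphism. Its target is the Spencer resolution of $K$. By (S2), the filtered complex $R\Gamma(Q,K)$ is therefore the direct image to $P$ of $j_!\bQ^H_U[d]$.

This direct image is $\iota_!\bQ^H_U[d]$, where $\iota\colon U\to P$ is the inclusion. As $\iota$ is an affine immersion, it is a single mixed Hodge module $M_!$. By (S1), $R\Gamma(Q,F_\ell K)=F_\ell M_!$ in degree zero.

There is a surjection of mixed Hodge modules $M_!\to\IC_X$ whose kernel is supported on $\{g=0\}$, and it is strict by (S1). The map $\rho$ kills this kernel. It thus induces a non-zero map $\IC_X\to H^c_{X_h}(\omega_{P_h})$. Since $\IC_X$ is the unique simple submodule of the target, this map is a scalar multiple of the inclusion.
\end{proof}

\subsection{Reduction modulo $p^{m+1}$}\label{ss:reduction}
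Spread out the data of Subsection \ref{ss:toric} over a finitely generated $\bZ$-subalgebra $S\subseteq\bC$. For $\ell\leq m$, put
\[
\Gamma_\ell:=H^0(Q_S,F_\ell K_S),\qquad M_\ell:=\rho(\Gamma_\ell).
\]
By Proposition \ref{prop:char0}, $M_\ell$ is a model of $F_\ell\IC_X$, so it agrees with any given model once $S$ is large enough. After enlarging $S$, we may assume the following.
\begin{enumerate}
\item[(R1)] $S$ is smooth over $\bZ$ and $m!$ is invertible in $S$. The pair $(Y_S,E_S)$ has relative simple normal crossings. Every fibre $X_s$ is integral and meets $\{h\neq0\}$.
\item[(R2)] $H^j(Q_S,F_\ell K_S)=0$ for $j\neq0$, and $\Gamma_\ell$ is flat over $S$.
\item[(R3)] $M_\ell$ and $M_\ell/hM_\ell$ are flat over $S$, and $(M_\ell)_h=H^c_{X_h}(\omega)[I^{\ell+1}]$ over $S$.
\item[(R4)] $M_m\subseteq hM_0\cdot\cD^{(0)}$.
\end{enumerate}
Conditions (R2) and (R3) follow from Proposition \ref{prop:char0} and generic freeness. Condition (R4) holds because $M_m$ is finitely generated and the simple module $\IC_X$ is generated by $hF_0\IC_X$.

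Fix a closed point $s\in\Spec S$, with residue field $k$ of characteristic $p>m$. By smoothness, $S\to k$ lifts to a map $S\to\Lambda$. \emph{From now on all objects are base changed to $\Lambda$}, and $A$ is the ring of $P_\Lambda$.

The terms of $F_\ell K_S$ are flat over $S$. So (R2) gives
\begin{equation}\label{eq:basechange}
R\Gamma(Q,F_\ell K)=\Gamma_\ell,\qquad R\Gamma(Q,F_\ell\bar K)=\Gamma_\ell/p\Gamma_\ell\qquad(\ell\leq m).
\end{equation}
By (R3), the element $h$ is a non-zero-divisor on $M_\ell$ and on $\bar M_\ell$. Hence $M_\ell$ is a $\Lambda$-flat submodule of $\sH_m$, and $\bar M_\ell$ is a submodule of $\sH_0$. Set
\[
N:=\sum_{\ell=0}^mp^\ell M_\ell\subseteq\sH_m.
\]
Since $m<p$, the ring $\cE$ is generated by $A$ and the $p\partial_i$. As $M_\ell\partial_i\subseteq M_{\ell+1}$ for $\ell<m$, it follows that $N\cE\subseteq N$.

We will need the analogue of $N$ for sheaves. For $\mathcal F\in\{B,K,L,L_Y\}$, put
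\[
\cN\mathcal F:=\sum_{\ell=0}^mp^\ell F_\ell\mathcal F.
\]
Locally, as in \eqref{eq:smoothO}, the filtration on each term of $\mathcal F$ is split by flat $\Lambda$-modules $\mathcal F_\ell$, and $\cN\mathcal F=\bigoplus p^\ell\mathcal F_\ell$. This gives the following facts, where $J_Y:=(p,I_Y)$.
\begin{enumerate}
\item[(N1)] $\cN B=B[J_Y^{m+1}]$.
\item[(N2)] The maps $u\mapsto p^\ell u$ induce an isomorphism $\bigoplus_{\ell\leq m}\gr_\ell\bar{\mathcal F}\cong\cN\mathcal F/p\cN\mathcal F$.
\item[(N3)] The subcomplexes $\sum_{\ell\geq j}p^\ell F_\ell\mathcal F$ filter $\cN\mathcal F$. Multiplication by $p^j$ identifies $F_j\bar{\mathcal F}$ with the $j$-th graded piece.
\end{enumerate}

\subsection{The trace on the Spencer complex}
The standard pairs $(\phi,\psi)$ on the charts of $Q=V\times P$ glue. Indeed, on the torus of $V$ they are given by $\chi^a\mapsto\chi^{pa}$ and $\chi^a\,d\!\log\chi\mapsto\chi^{a/p}\,d\!\log\chi$, whichever chart is used. We do not assume that $\phi$ preserves $Y$ as a scheme.

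View $L^{-i}$ as $\cH om(\Omega^i_Q(\log G),B)$, and define
\[
\Psi\colon L\to L,\qquad\Psi(u)(\beta):=\psi\big(u(\phi^*\beta)\big).
\]
In a chart with coordinates $z_j$, take the basis of $\Theta$ given by $\xi_j=z_j\partial_j$ if $z_j$ defines a component of $G$, and by $\xi_j=\partial_j$ otherwise. Put $\epsilon_j=1$ in the first case and $\epsilon_j=z_j^{p-1}$ in the second. Then
\begin{equation}\label{eq:Psi}
\Psi(u\otimes\xi_\alpha)=p^{|\alpha|}\,\psi\Big(u\prod_{j\in\alpha}\epsilon_j\Big)\otimes\xi_\alpha.
\end{equation}
By \eqref{eq:commute}, $\Psi$ is a map of complexes. It preserves $K$, and $\rho\Psi=\psi\rho$ by Lemma \ref{lem:res}.

\begin{lemma}\label{lem:div}
We have $\Psi(F_mL)\subseteq\cN L$ and $\Psi(F_mK)\subseteq\cN K$.
\end{lemma}
\begin{proof}
We have $\phi(J_Y)\subseteq(p,I_Y^p)$, and so $\phi(J_Y^{m+1})\subseteq I_Y^p$. Since $m<p$, the ideal $I_Y^p$ kills $F_mB$. Therefore $\psi(F_mB)\subseteq B[J_Y^{m+1}]=\cN B$. By \eqref{eq:Psi}, $\Psi$ maps $F_mL^{-i}$ into
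\[
\sum_\ell p^{\ell+i}F_\ell B\otimes\textstyle\bigwedge^i\Theta\displaystyle=\sum_\ell p^{\ell+i}F_{\ell+i}L^{-i}.
\]
The same computation applies to $K$.
\end{proof}

By (N2), the map $\Psi$ induces
\[
\bar\Psi\colon F_m\bar L\longrightarrow\cN L/p\cN L\cong\bigoplus_{\ell\leq m}\gr_\ell\bar L.
\]

\begin{proposition}\label{prop:DI}
The map $\bar\Psi$ is a quasi-isomorphism.
\end{proposition}
\begin{proof}
We work near a point $y\in Y$. Among the coordinates of a chart of $Q$, choose $z_1,\dots,z_d$ which restrict to coordinates on $Y$ near $y$, and which include the equations of the components of $G$ through $y$. This is possible because $E$ has normal crossings. Call the remaining coordinates $w_1,\dots,w_{c'}$.

Both $Q$ and $Y\times\bA^{c'}$ are \'etale over $\bA^{d+c'}$. They contain $Y$ compatibly, the latter as the graph of $w|_Y$. Our constructions are compatible with \'etale maps which preserve the coordinates, so we may replace $Q$ by $Y\times\bA^{c'}$.

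The coordinates $z$ give $Y$ a standard trace, and formula \eqref{eq:Psi} defines a map $\Psi_Y\colon L_Y\to L_Y$. Define $R\colon L\to L_Y$ by
\[
R(u\otimes\xi_\alpha):=
\begin{cases}
\Res(u)\otimes\xi_\alpha&\text{if $\xi_\alpha$ involves only the $z$-directions,}\\
0&\text{otherwise.}
\end{cases}
\]
By Lemma \ref{lem:res}, $R$ is a filtered map of complexes and $R\Psi=\Psi_YR$. It is a retraction of the inclusion $L_Y\subseteq L$. By \eqref{eq:koszul}, it is therefore a quasi-isomorphism on $\gr_\ell\bar L$ for $\ell\leq m$, and hence on $F_m\bar L$.

Since $m\geq d$, it remains to show that
\[
\bar\Psi_Y\colon\bar L_Y\longrightarrow\bigoplus_i\bar L_Y^{-i}[i],\qquad
u\otimes\xi_\alpha\longmapsto C\Big(u\prod_{j\in\alpha}\epsilon_j\Big)\otimes\xi_\alpha,
\]
is a quasi-isomorphism. This is a form of the Cartier isomorphism. By \'etale base change and the K\"unneth formula, it is enough to check it on $\bA^1$.

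There $\omega$ has the basis $e_a=z^a\,dz/z$ for $a\geq1$, and $C(e_{pa})=e_a$. If $\xi=z\partial$, then $e_a\xi=-ae_a$, so both cohomology groups have the basis $e_{pa}$. If $\xi=\partial$, then $e_a\xi=-(a-1)e_{a-1}$. The cokernel has the basis $e_{pa}$, the kernel has the basis $e_{pa-p+1}$, and $C(e_{pa-p+1}z^{p-1})=e_a$. In each case $\bar\Psi_Y$ maps these bases bijectively to the basis $e_a$.
\end{proof}

\subsection{Proof of the comparison theorem}

\begin{proposition}\label{prop:divisibility}
We have $\cC(M_m)=N$.
\end{proposition}
\begin{proof}
By \eqref{eq:basechange}, the map $\Gamma_j\to H^0(Q,F_j\bar K)$ is surjective. Induction along the filtration (N3) then shows that
\begin{equation}\label{eq:generated}
H^0(Q,\cN K)\ \text{ is generated by the images of the maps }\ p^j\colon\Gamma_j\to H^0(Q,\cN K).
\end{equation}
Hence $\rho(H^0(Q,\cN K))=N$. By Lemma \ref{lem:div},
\[
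\psi(M_m)=\rho\Psi(\Gamma_m)\subseteq N.
\]
As $N\cE\subseteq N$, we get $\cC(M_m)\subseteq N$.

We turn to the opposite inclusion. By \eqref{eq:basechange}, the complexes $F_\ell\bar K$ and $\gr_\ell\bar K$ have no hypercohomology in positive degrees for $\ell\leq m$, and
\[
H^0(\gr_\ell\bar K)=\coker\big(\Gamma_{\ell-1}\to\Gamma_\ell/p\Gamma_\ell\big).
\]
Since $L$ is the total complex of $\DR_P(K)$, this vanishing has two consequences. The map $\Gamma_m\to H^0(F_m\bar L)$ is surjective, and
\begin{equation}\label{eq:coker}
H^0(\gr_\ell\bar L)=H^0(\gr_\ell\bar K)\Big/\sum_iH^0(\gr_{\ell-1}\bar K)\,\partial_i.
\end{equation}

Put $N^+:=pN+\sum_iN\,p\partial_i$. Send $u\in\Gamma_\ell$ to $p^\ell\rho(u)\in N/N^+$. This kills $p\Gamma_\ell$, the image of $\Gamma_{\ell-1}$, and $\Gamma_{\ell-1}\partial_i$. By \eqref{eq:coker}, we obtain a surjection
\[
\bar\rho\colon\bigoplus_{\ell\leq m}H^0(\gr_\ell\bar L)\longrightarrow N/N^+.
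\]
The composition of $\bar\rho$ with the map $H^0(\cN K)\to H^0(\cN L/p\cN L)$ is $\rho$ modulo $N^+$. Indeed, this holds on the generators \eqref{eq:generated} by the definition of (N2). Consequently, the composition
\[
\Gamma_m\longrightarrow H^0(F_m\bar L)\xrightarrow{\ \bar\Psi\ }\bigoplus_{\ell\leq m}H^0(\gr_\ell\bar L)\xrightarrow{\ \bar\rho\ }N/N^+
\]
is $\rho\Psi=\psi\rho$ modulo $N^+$. All three arrows are surjective, the middle one by Proposition \ref{prop:DI}. Thus
\[
N=\cC(M_m)+pN+\sum_iN\,p\partial_i.
\]
Any product of $m+1$ of the operators $p$ and $p\partial_i$ is zero. Substituting this equality into itself repeatedly, we get $N=\cC(M_m)$.
\end{proof}

\begin{theorem}\label{thm:main}
With the notation of Subsection \ref{ss:reduction},
\[
\sT_m=\sum_{\ell=0}^mp^\ell M_\ell=\cC(hM_0),\qquad\text{and}\qquad
\tau_\ell(X_s,P_s)=\bar M_\ell\quad\text{for all }\ell\leq m.
\]
\end{theorem}
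\begin{proof}
Since $N\subseteq M_m$, Proposition \ref{prop:divisibility} shows that $N$ is stable. It is full because $\bar M_0\neq0$. Hence $\sT_m\subseteq N$.

By Proposition \ref{prop:divisibility}, (R4) and Lemma \ref{lem:C}(3),
\[
N=\cC(M_m)\subseteq\cC(hM_0)\subseteq\cC(N\fa)\subseteq N,\qquad\text{where }\fa:=(p,h).
\]
So all these modules are equal. By (R3) and Theorem \ref{thm:exist}, we have $N_h\subseteq(\sO_m)_h=(\sT_m)_h$. Thus $N\fa^r\subseteq\sT_m$ for some $r\geq0$. If $r\geq1$, then Lemma \ref{lem:C}(2) gives
\[
N\fa^{r-1}=\cC(N\fa)\fa^{r-1}\subseteq\cC(N\fa^r)\subseteq\cC(\sT_m)\subseteq\sT_m.
\]
By descending induction on $r$, we conclude that $N=\sT_m$.

As $M_m$ is flat over $\Lambda$, we have
\[
p^mM_m\subseteq N[p]\subseteq M_m[p]=p^mM_m.
\]
This says that $\tau_m=\bar M_m$. For $\ell<m$, Lemma \ref{lem:levels} identifies $\sT_\ell$ with the reduction of $\sum_{j\leq\ell}p^jM_j$ modulo $p^{\ell+1}$, and the same argument applies.
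\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The first assertion follows from Theorem \ref{thm:main} applied to a finite affine cover of $P$.

For the second, recall that $m\geq d$, and enlarge $S$ so that the models of $\gr^F_\ell\IC_X$ are flat over $S$ for $\ell\leq d$. Then $(\IO^i_X)_s$ is computed by reducing the graded de Rham complex term by term. The identification $(F_\ell\IC_X)_s=\tau_\ell$ takes place inside $\cH^c_{X_s}(\omega_{P_s})$, so it respects the action of vector fields. Hence the reduced complex is $\tau\Omega^i_{X_s}$.
\end{proof}

\section{Higher test modules and $m$-rational singularities}

\subsection{Arbitrary varieties}

\begin{proof}[Proof of Corollary \ref{cor:C}]
After enlarging $S$, the cohomology sheaves of the models of $\IO^i_X$ are flat over $S$ and commute with base change. If $X$ is projective, the same holds for their hypercohomology. In view of Theorem \ref{thm:B}, it suffices to prove the two statements for $\IO^i_X$ in characteristic zero.

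For (2), we have $H^j(X,\IO^i_X)=\gr^i_FI\!H^{i+j}(X,\bC)$ by (S1).

For (1), a normal variety is pre-$m$-rational if and only if $\cH^0(\underline\Omega^i_X)\to\IO^i_X$ is an isomorphism for all $i\leq m$; see \cite[Lemma 3.2]{KLV25}. This is equivalent to the vanishing of $\cH^{>0}(\IO^i_X)$ for $i\leq m$. Indeed, for $i=0$ either condition says that $X$ has rational singularities. In that case $\cH^0(\underline\Omega^i_X)=\cH^0(\IO^i_X)=\Omega^{[i]}_X$ for every $i$, by \cite{KS21}.
\end{proof}

\subsection{Complete intersections}\label{ss:lci}
We return to the notation of Section \ref{s:foundations}, and assume that $X$ is a local complete intersection. Working locally, we may assume that $A$ has coordinates and that $J=(p,f_1,\dots,f_c)$. The map $\Lambda[y_1,\dots,y_c]\to A$ given by $y_j\mapsto f_j$ is flat along $X$. Flat base change of \eqref{eq:smoothO} gives
\begin{equation}\label{eq:lciO}
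\sO_m=\sum_{|a|\leq m}A\cdot p^{|a|}\Big[\frac{dx}{f_1^{a_1+1}\cdots f_c^{a_c+1}}\Big].
\end{equation}

\begin{lemma}\label{lem:maximal}
The module $\tau_m$ is maximal if and only if $\sT_m=\sO_m$. This condition does not depend on the embedding of $X$.
\end{lemma}
\begin{proof}
By \eqref{eq:lciO}, the reduction map $\sO_m\to\sO_{m-1}$ is surjective with kernel $p^mH^c_X(\omega_P)[I^{m+1}]$. So $\sT_m=\sO_m$ implies that $\tau_m$ is maximal.

Conversely, suppose that $\tau_m$ is maximal. Then so is $\tau_{m-1}$, because it contains $I\tau_m=H^c_X(\omega_P)[I^m]$. By induction, $\sT_{m-1}=\sO_{m-1}$. Hence $\sT_m$ and $\sO_m$ have the same image in $\sH_{m-1}$ and the same $p$-torsion, so they are equal.

The last claim follows from Lemma \ref{lem:product}, as in the proof of Theorem \ref{thm:A}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
(1) Using a graph embedding, we may assume that $Z$ is cut out on $X$ by one of the coordinates, say $t$. We mark the objects attached to $Z\subseteq\{t=0\}$ with a prime and use standard traces.

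Restriction to $t=0$ identifies $H^c_X(\omega_A)/tH^c_X(\omega_A)$ with $H^c_Z(\omega_{A/t})$. By \eqref{eq:lciO}, and since $t$ is a non-zero-divisor on $H^c_X(\omega_A)$, it identifies $\sO_m/t\sO_m$ with $\sO'_m$. It commutes with the differential operators in the other coordinates, and it carries $u\mapsto\psi(ut^{p-1})$ to $\psi'$. So the image of $\sT_m$ in $\sO'_m$ is stable.

This image is also full, because $X$ is smooth at the generic points of the reduced Cartier divisor $Z$. It therefore contains $\sT'_m=\sO'_m$. Thus $\sO_m=\sT_m+t\sO_m$, and we conclude by Nakayama's lemma.

(2) For $g$ outside the minimal primes of $J$, put $N(g):=\sum_{e\geq0}\psi^e(g\sO_m)$. Since $m<p$, we have $\cE\subseteq\cD^{(0)}$, so $N(g)\cE$ is stable by Lemma \ref{lem:C}(3). It is full, and hence contains $\sT_m$. It equals $\sT_m$ when $g\sO_m\subseteq\sT_m$, and such a $g$ exists.

Let $\fn\subseteq A$ be the maximal ideal of $x$. As $I\subseteq\fm_x^2$, we have $\partial_i(f_j)\in\fn$. By \eqref{eq:lciO}, it follows that $\sO_m\,p\partial_i\subseteq\fn\sO_m$, and so $N(g)\cE\subseteq N(g)+\fn\sO_m$. By Nakayama's lemma, $\sT_m=\sO_m$ at $x$ if and only if $N(g)=\sO_m$ at $x$ for every $g$.

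Now take $\psi$ to be the Grothendieck trace. Local duality pairs $\sO_m=\Ext^c_A(A/J^{m+1},\omega_A)$ with $H^d_x(A/J^{m+1})$, and makes $\psi$ the transpose of $\phi$. The orthogonal complement of $N(g)$ is
\[
\{z\in H^d_x(A/J^{m+1})\mid g\,\phi^e(z)=0\text{ for all }e\geq0\}.
\]
This proves (2).

Finally, let $X$ be a complex local complete intersection variety. By \cite[Theorems 1.1 and 1.4]{CDM24}, $X$ is $m$-rational if and only if the inclusion
\[
F_m\IC_X\subseteq\cH^c_X(\omega_P)[I^{m+1}]
\]
is an equality. The right hand side commutes with reduction modulo $p\gg0$, and the cokernel is flat over $S$ once $S$ is large enough. The last assertion therefore follows from Theorem \ref{thm:B}.
\end{proof}

\begin{thebibliography}{KTT+24}

\bibitem[BK81]{BK81} J.-L.~Brylinski and M.~Kashiwara, \emph{Kazhdan--Lusztig conjecture and holonomic systems}, Invent. Math. \textbf{64} (1981).

\bibitem[Bli04]{Bli04} M.~Blickle, \emph{The intersection homology $D$-module in finite characteristic}, Math. Ann. \textbf{328} (2004).

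\bibitem[BV23]{BV23} F.~Beukers and M.~Vlasenko, \emph{Dwork crystals III: from excellent Frobenius lifts towards supercongruences}, Int. Math. Res. Not. (2023).

\bibitem[CDM24]{CDM24} Q.~Chen, B.~Dirks and M.~Musta\c{t}\u{a}, \emph{The minimal exponent and $k$-rationality for local complete intersections}, J. \'Ec. polytech. Math. \textbf{11} (2024).

\bibitem[DI87]{DI87} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987).

\bibitem[Dod22]{Dod22} C.~Dodd, \emph{Differential operators, gauges, and mixed Hodge modules}, arXiv:2210.12611.

\bibitem[DW26]{DW26} B.~Dirks and J.~Witaszek, \emph{$F$-nilpotence and Hodge filtrations beyond isolated singularities}, arXiv:2609.07804.

\bibitem[FM87]{FM87} J.-M.~Fontaine and W.~Messing, \emph{$p$-adic periods and $p$-adic \'etale cohomology}, Contemp. Math. \textbf{67} (1987).

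\bibitem[Har66]{Har66} R.~Hartshorne, \emph{Residues and duality}, Lecture Notes in Math. \textbf{20}, Springer, 1966.

\bibitem[Har98]{Har98} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998).

\bibitem[Har01]{Har01} N.~Hara, \emph{Geometric interpretation of tight closure and test ideals}, Trans. Amer. Math. Soc. \textbf{353} (2001).

\bibitem[Kat87]{Kat87} K.~Kato, \emph{On $p$-adic vanishing cycles (application of ideas of Fontaine--Messing)}, Adv. Stud. Pure Math. \textbf{10} (1987).

\bibitem[KLV25]{KLV25} S.~Kov\'acs, P.~Lank and S.~Venkatesh, \emph{Simple criteria for higher rational singularities}, arXiv:2507.07351.

\bibitem[KS21]{KS21} S.~Kebekus and C.~Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. \textbf{34} (2021).

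\bibitem[KTT+24]{KTT24} T.~Kawakami, T.~Takamatsu, H.~Tanaka, J.~Witaszek, F.~Yobuko and S.~Yoshikawa, \emph{Quasi-$F$-splittings in birational geometry III}, arXiv:2408.01921.

\bibitem[KW24]{KW24} T.~Kawakami and J.~Witaszek, \emph{Higher $F$-injective singularities}, arXiv:2412.08887.

\bibitem[KW26]{KW26} T.~Kawakami and J.~Witaszek, \emph{Higher $F$-rational singularities}, arXiv:2604.12362.

\bibitem[Maz73]{Maz73} B.~Mazur, \emph{Frobenius and the Hodge filtration (estimates)}, Ann. of Math. \textbf{98} (1973).

\bibitem[MP19]{MP19} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge ideals}, Mem. Amer. Math. Soc. \textbf{262} (2019).

\bibitem[MS97]{MS97} V.~B.~Mehta and V.~Srinivas, \emph{A characterization of rational singularities}, Asian J. Math. \textbf{1} (1997).

\bibitem[Sai90]{Sai90} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990).

\bibitem[Smi97]{Smi97} K.~E.~Smith, \emph{$F$-rational rings have rational singularities}, Amer. J. Math. \textbf{119} (1997).

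\bibitem[Smi00]{Smi00} K.~E.~Smith, \emph{The multiplier ideal is a universal test ideal}, Comm. Algebra \textbf{28} (2000).

\bibitem[SZ19]{SZ19} M.~Sheng and Z.~Zhang, \emph{On the decomposition theorem for intersection de Rham complexes}, arXiv:1904.06651.

\end{thebibliography}

\end{document}
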